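\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\H}{\mathbb H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\W}{\mathcal W}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Disc}{Disc}

\begin{document}

\title[Weierstrass points on modular curves]{The distribution of Weierstrass points on modular curves of large level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact Riemann surface of genus $g\ge2$ has $g^3-g$ Weierstrass points, counted with their weights. For modular curves, the classical results on the position of these points in the upper half-plane concern cusps and fixed points of automorphisms. The equidistribution theorem of Mumford and Neeman concerns line bundles of growing degree on a fixed curve. Neither says where the bulk of the Weierstrass points of a modular curve lie.

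We prove that the Weierstrass points of $X_\Gamma$ become equidistributed for the hyperbolic measure, with error $O(1/\log g)$, as $\Gamma$ runs through all congruence subgroups of $\SL_2(\Z)$. Almost every translate of the standard fundamental domain contains $(1+o(1))g^2/12$ of them, and each has weight $O(g^2/\log^2g)$. We also prove equidistribution for congruence Shimura curves and for Weil--Petersson random surfaces.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Let $X$ be a compact Riemann surface of genus $g\ge2$, with canonical bundle $\Omega$. Let $L$ be a line bundle of degree $d$ on $X$, and put $h=h^0(L)$. At a point $P$, the non-zero sections of $L$ vanish to $h$ distinct orders $a_0<\dots<a_{h-1}$. The \emph{weight} of $P$ is
\[
w_L(P)=\sum_{j=0}^{h-1}(a_j-j).
\]
This is the order at $P$ of the Wronskian of a basis of $H^0(X,L)$, which is a section of $L^h\otimes\Omega^{h(h-1)/2}$. The total weight is therefore
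\begin{equation}\label{e:total}
N_L=hd+h(h-1)(g-1).
\end{equation}
For $L=\Omega$ we write $w(P)$. The points with $w(P)>0$ are the \emph{Weierstrass points}, and their total weight is $g^3-g$.

If $X$ is fixed and $d\to\infty$, the distribution of these points is well understood. Olsen \cite{Olsen} proved that they become dense. Neeman \cite{Neeman}, following a suggestion of Mumford, proved that they become equidistributed for the Bergman measure. Burnol \cite{Burnol} studied them by Arakelov theory, and Amini \cite{Amini} proved a non-archimedean analogue.

The ordinary Weierstrass points lead to a different question: take $L=\Omega$ and let the curve vary. The degree is then only about twice the genus, and the results above give no information. We answer this question for modular curves and for some other families.

\subsection{Weierstrass points in the level aspect}
The Weierstrass points of modular curves have been studied since the work of Petersson \cite{Petersson} and Schoeneberg \cite{Schoeneberg} on the cusps of $X(N)$. Lehner and Newman \cite{LN} and Atkin \cite{Atkin} showed that the cusp $\infty$ is a Weierstrass point of $X_0(N)$ for most non-squarefree $N$. Ogg \cite{Ogg} showed that it is not one when $N=p$ is prime, and that the Weierstrass points of $X_0(p)$ are supersingular modulo $p$. Rohrlich \cite{Rohrlich} and Ahlgren and Ono \cite{AO} refined the last statement to exact congruences.

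Over the complex numbers, these works locate only special points. We know of no earlier result describing the archimedean distribution of the whole set.

Let $\Gamma\subset\SL_2(\Z)$ be a congruence subgroup of index $I$ containing $-1$, and let $X_\Gamma$ be the compactification of $\Gamma\backslash\H$. For $z\in\H$, write $w(z)$ for the weight of the image of $z$ in $X_\Gamma$. Let $\F$ be the interior of the standard fundamental domain of $\SL_2(\Z)$.

\begin{theorem}[A special case of Theorem \ref{t:general}]\label{t:equi}
Let $\phi\in C_c^\infty(\F)$. If $X_\Gamma$ has genus $g\ge2$, then
\[
\frac1I\sum_{\gamma\in\Gamma\backslash\SL_2(\Z)}
\left|\frac{12}{g^2}\sum_{z\in\F}w(\gamma z)\phi(z)
-\frac3\pi\int_\F\phi\,\frac{dx\,dy}{y^2}\right|
\ll_\phi\frac1{\log g}.
\]
In particular, as $g\to\infty$, the images of the Weierstrass points in $X(1)$, counted with their weights, become equidistributed for $\frac3\pi y^{-2}\,dx\,dy$. Moreover, all but $o(I)$ of the $I$ translates $\gamma\F$ contain Weierstrass points of total weight $(1+o(1))g^2/12$.
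\end{theorem}

The theorem covers $X_0(N)$, $X_1(N)$, $X(N)$ and the Cartan modular curves, with no condition on the factorization of $N$.

\subsection{Weights and gap sequences}
On any curve $w(P)\le g(g-1)/2$, with equality at the branch points of a hyperelliptic curve. On a modular curve, the gap sequence at every point is close to the generic one.

\begin{theorem}\label{t:weight}
There is an absolute constant $c>0$ with the following property. If $X_\Gamma$ has genus $g\ge2$, then every line bundle $M$ of degree $m\in[0,2g]$ on $X_\Gamma$ satisfies
\[
h^0(M)=\max(m-g,0)+O\left(\frac{g^{1-c|m/g-1|}}{\log g}\right).
\]
Every point $P\in X_\Gamma$, cuspidal or not, satisfies $w(P)\ll g^2/\log^2g$.
\end{theorem}

For example, take $X_0(N)$ and $M=\Omega(-g\infty)$. The theorem says that the first $g$ Fourier coefficients determine a cusp form of weight $2$ up to a subspace of dimension $O(g/\log g)$. The valence formula needs about $2g$ coefficients to determine the form.

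\subsection{Other families of curves}
Only geometric properties of $X_\Gamma$ enter the proof, so the method applies more widely. For a closed hyperbolic surface $X$ with area measure $\mu$, put
\[
\Disc(X)=\sup_{\|\phi\|_{C^2}\le1}
\left|\frac1{g^3-g}\sum_{P\in X}w(P)\phi(P)-\frac1{\mu(X)}\int_X\phi\,d\mu\right|.
\]
The test functions here may oscillate at unit scale, although the area of $X$ grows linearly with $g$.

\begin{theorem}\label{t:other}
\begin{enumerate}
\item Let $\Gamma_*$ be the group of norm one units of an order in a quaternion division algebra over a totally real field, split at exactly one real place. For torsion-free congruence subgroups $\Gamma\subset\Gamma_*$ we have $\Disc(\Gamma\backslash\H)\ll_{\Gamma_*}1/\log g$.
\item For each $\epsilon>0$ there is a constant $C_\epsilon$ such that, for all large $g$, a Weil--Petersson random surface of genus $g$ satisfies $\Disc(X)\le C_\epsilon/\log g$ with probability at least $1-\epsilon$.
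\end{enumerate}
\end{theorem}

\subsection{The size of the Wronskian}
Fix an orthonormal basis of holomorphic differentials. Expand it in a hyperbolic disc coordinate centred at a point $x$, and let $D(x)$ be the determinant of the first $g$ Taylor coefficients. As in the work of Shiffman and Zelditch \cite{SZ} and Rudnick \cite{Rudnick} on zeros of holomorphic sections, equidistribution follows from an $L^1$ estimate for the logarithm. We need $\log|D|=o(g^2)$ on average. The upper bound is easy. We obtain the lower bound in three steps.

First, multiplication by the exponential of a Green function turns a differential that vanishes to order $n$ at $x$ into a section of a bundle of smaller curvature. The mean value inequality on large hyperbolic discs then bounds the number of such differentials. We show that this bound persists for differentials that only \emph{almost} vanish to order $n$.

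Second, a greedy selection produces $g$ Taylor coefficients whose determinant is at least $\exp(-O(g^{2-c}))$. Their indices need not be $0,\dots,g-1$, but the total displacement is $O(g^2/\log^2g)$.

Third, for most $x$ we move the indices back to $0,\dots,g-1$, losing a factor $g^{O(1)}$ for each unit of displacement. This uses up one of the two logarithms and leaves $\log|D(x)|\ge-O(g^2/\log g)$.

\subsection{Further remarks}
Several ingredients are borrowed. Bounding multiplicities by integration over embedded balls is the method of DeGeorge and Wallach \cite{DW}, and the first assertion of Theorem \ref{t:weight} is a direct application of it. The third step uses the classical factorization of a differential operator by Wronskians \cite{Polya}. Closing up cusps while keeping a spectral gap is an idea found in the work of Brooks \cite{Brooks}. The use of the large dimensions of representations of $\SL_2(\Z/q\Z)$ follows Sarnak and Xue \cite{SX}.

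Our results are statistical. They do not decide whether a given point is a Weierstrass point. In particular they leave open the question, raised in \cite{Atkin}, of whether $\infty$ can be a Weierstrass point of $X_0(N)$ for squarefree $N$. We do not claim that the logarithmic error terms are optimal.

\subsection*{Notations}
We write $Y\ll Z$ or $Y=O(Z)$ if $|Y|\le CZ$, and $Y\asymp Z$ if $Y\ll Z\ll Y$. The positive constants $c$ and $C$ may change at each occurrence. We put $t^+=\max(t,0)$. On a Riemannian surface, $\mu$ is the area measure, $\kappa$ is the Gauss curvature, $\Delta$ is the non-positive Laplacian, and $B(x,r)$ is the open ball of radius $r$ about $x$. The unit disc carries the hyperbolic metric $4|dz|^2/(1-|z|^2)^2$, for which $\Delta\log(1-|z|^2)=-1$.

\section{Taylor minors and mean values}\label{s:local}
The two estimates in this section concern functions on a disc.

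\subsection{Preliminaries on hyperbolic discs}
For $T>0$ and real $t$, put
\[
\psi_T(t)=\left(\int_0^Te^{-tu}\,du\right)^{-1}=\frac{t}{1-e^{-Tt}}.
\]
The derivative of $\psi_T$ lies between $0$ and $1$. Since $u/(e^u-1)\le e^{-u/2}$ for $u>0$, we have
\begin{equation}\label{e:psi}
\psi_T(t)=t^++\frac{|t|}{e^{T|t|}-1}\le t^++\frac{e^{-T|t|/2}}T.
\end{equation}

\begin{lemma}\label{l:mean}
Let $F$ be holomorphic on the hyperbolic ball $B(0,r)$, let $b$ be real, and put $T=2\log\cosh(r/2)$. Then
\[
|F(0)|^2\le\frac{\psi_T(2b-1)}{4\pi}\int_{B(0,r)}|F|^2(1-|z|^2)^{2b}\,d\mu.
\]
\end{lemma}

\begin{proof}
The mean of $|F|^2$ on each circle about $0$ is at least $|F(0)|^2$. The substitution $1-|z|^2=e^{-u}$ gives
\[
\int_{B(0,r)}(1-|z|^2)^{2b}\,d\mu=4\pi\int_0^Te^{-(2b-1)u}\,du.\qedhere
\]
\end{proof}

\subsection{Comparison of minors}
Let $F_1,\dots,F_h$ be holomorphic near $0$, and let $W_i$ be the Wronskian of $F_1,\dots,F_i$. For a set $S$ of $h$ non-negative integers, let $D_S$ be the determinant formed by the coefficients of $z^a$ in $F_i$, where $a\in S$ and $1\le i\le h$. Put
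\[
w(S)=\sum_{a\in S}a-\frac{h(h-1)}2,\qquad S_0=\{0,\dots,h-1\}.
\]
Thus $D_{S_0}=W_h(0)/\prod_{j<h}j!$.

\begin{proposition}\label{p:compare}
Let $K\ge1$. Suppose that on the closed disc $|z|\le1/K$ the $F_i$ are holomorphic, the $W_i$ have no zeros, and $|W_i'/W_i|\le K$ for $1\le i\le h$. Then for every $S$,
\[
|D_S|\le h!\,(e^4hK)^{w(S)}\,|D_{S_0}|.
\]
\end{proposition}

\begin{proof}
Put $W_0=W_{-1}=1$. Let $v_i$ be the constant multiple of $W_iW_{i-2}/W_{i-1}^2$ with $v_i(0)=1$. We claim that the functions
\[
y_1=v_1,\qquad y_2=v_1\int_0^zv_2,\qquad
y_i=v_1\int_0^zv_2\int_0v_3\cdots\int_0v_i\quad(i\le h)
\]
form a basis of the span of the $F_i$. Indeed, the Wronskian of $(F_2/F_1)',\dots,(F_i/F_1)'$ equals $W_i/F_1^i$. So the functions $v$ attached to the system $(F_2/F_1)',\dots,(F_h/F_1)'$ are $v_2,\dots,v_h$, and the claim follows by induction on $h$.

On the disc we have $|v_i'/v_i|\le4K$, and hence $|v_i|\le e^4$. By Cauchy's inequality, the Taylor series of $v_i$ is majorized coefficientwise by $(1-K_1z)^{-1}$, where $K_1=e^4K$. Integrating $z^{k-1+m}$ with $m\ge0$ produces the factor $1/(k+m)\le1/k$. It follows that $(i-1)!\,y_i$ has leading term $z^{i-1}$ and is majorized by $z^{i-1}(1-K_1z)^{-i}$. Since $\binom{h+m-1}{m}\le h^m$, the coefficient of $z^a$ in $(i-1)!\,y_i$ is at most $(hK_1)^{a-i+1}$ in absolute value. It is zero if $a<i-1$.

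The ratio $D_S/D_{S_0}$ does not depend on the basis. In the basis $(i-1)!\,y_i$ we have $D_{S_0}=1$, and each of the $h!$ terms in the expansion of $D_S$ is at most $(hK_1)^{w(S)}$ in absolute value.
\end{proof}

\section{Sections that almost vanish at a point}\label{s:vanish}

\subsection{Generalities}
Let $X$ be a compact Riemann surface of genus $g\ge2$ with a smooth conformal metric, and put $V=\mu(X)$. Let $X(r)$ be the set of $x$ such that $B(x,r)$ is isometric to a hyperbolic ball of radius $r$ centred at $x$.

\begin{definition}\label{d:adm}
Let $A\ge2$ and $0<\eta\le1/2$. We call $X$ \emph{$(A,\eta)$-admissible} if the following conditions hold.
\begin{enumerate}
\item[(H1)] Each $y\in X$ is the centre of a holomorphic coordinate disc $U_y=\{|z|<1\}$ on which the metric is $e^{2\sigma}|dz|^2$ with $\|\sigma\|_{C^2}\le A$.
\item[(H2)] The first non-zero eigenvalue of $-\Delta$ is at least $1/A$.
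\item[(H3)] The complement of $X(\eta\log g)$ has area at most $Ag^{1-\eta}$.
\end{enumerate}
\end{definition}

Until the end of Section \ref{s:proof}, the surface $X$ is $(A,\eta)$-admissible and all constants depend only on $A$ and $\eta$. We assume that $g$ is large in terms of these two numbers. Put
\[
R=\eta\log g-2,\qquad r=R/4.
\]
By (H1) the curvature is bounded, each $U_y$ has bounded diameter, and $\mu(B(y,t))\asymp t^2$ for $t\le1$. The Gauss--Bonnet theorem and (H3) give
\begin{equation}\label{e:area}
V=4\pi g+O(g^{1-\eta}).
\end{equation}

Let $G(x,y)$ be the symmetric Green function, defined by
\[
\Delta G(x,\cdot)=-2\pi(\delta_x-1/V),\qquad\int_XG(x,\cdot)\,d\mu=0.
\]

\begin{lemma}\label{l:green}
Write $t=\dist(x,y)$. Then
\[
-C\,\frac{\log g}g\le G(x,y)\le
\begin{cases}C(1+\log(1/t))&\text{if }t\le1,\\ Ce^{-ct}&\text{if }t\ge1.\end{cases}
\]
Consequently $\int_X|G(x,\cdot)|\,d\mu\ll\log g$, and $\int_ZG(x,\cdot)^+\,d\mu\ll\mu(Z)^{1/2}$ for every set $Z$ of area $O(1)$.
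\end{lemma}

\begin{proof}
Let $p_\tau$ be the heat kernel. Bounded curvature and the lower bound for the areas of small balls give $p_\tau(x,x)\ll1/\tau$ for $\tau\le1$, by \cite{LY}. As $p_\tau(x,x)$ decreases with $\tau$, it is $O(\max(1,1/\tau))$ for all $\tau$. By \cite{Grigoryan}, this diagonal bound implies the Gaussian bound
\[
0\le p_\tau(x,y)\ll\max(1,1/\tau)\,e^{-t^2/(5\tau)}\qquad(\tau>0).
\]
The spectral expansion and (H2) give $p_\tau(x,y)-1/V\ll e^{-\tau/A}$ for $\tau\ge1$. Hence, for any $\tau_0\ge1$,
\[
\frac{G(x,y)}{2\pi}=\int_0^\infty\Big(p_\tau(x,y)-\frac1V\Big)d\tau
=\int_0^{\tau_0}p_\tau(x,y)\,d\tau-\frac{\tau_0}V+O(e^{-\tau_0/A}).
\]
Take $\tau_0=A\log g$ for the lower bound and $\tau_0=\max(1,t)$ for the upper bounds. The $L^1$ bound follows from the lower bound, because $G(x,\cdot)$ has mean zero. The last assertion follows from the upper bounds and the Cauchy--Schwarz inequality.
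\end{proof}

A line bundle $M$ of degree $m$ has a Hermitian metric, unique up to a scalar, such that $\Delta\log|\mathbf e|=-2\pi m/V$ for every local holomorphic frame $\mathbf e$. We call this metric \emph{uniform}.

Let $x\in X(R)$, and let $z$ be a holomorphic isometry of $B(x,R)$ onto $B(0,R)$ with $z(x)=0$. Put $b=2\pi m/V$. For any frame $\mathbf e$ on this ball, the function $\log|\mathbf e|-b\log(1-|z|^2)$ is harmonic. We may therefore choose the frame so that
\begin{equation}\label{e:frame}
|\mathbf e|=(1-|z|^2)^b.
\end{equation}

\subsection{Dimensions of spaces of sections}
Put $c_0=\eta/(10A)$. For $0\le m\le Ag$, put
\[
\E(m)=\frac{g^{1-c_0|m/g-1|}}{\log g}.
\]
Then $g^{1-\eta}\ll\E(m)$. Summing a geometric series gives
\begin{equation}\label{e:sumE}
\sum_{0\le m\le Ag}\E(m)\ll\frac{g^2}{\log^2g}.
\end{equation}

\begin{lemma}\label{l:point}
Let $M$ be a line bundle of degree $m\in[0,Ag]$ with a uniform metric.
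\begin{enumerate}
\item If $s$ is a holomorphic section of $M$ on $U_y$, then $|s(y)|^2\ll\int_{U_y}|s|^2\,d\mu$.
\item If $y\in X(R)$ and $s$ is a holomorphic section of $M$ on $B(y,r)$, then
\[
|s(y)|^2\le\frac{(m-g)^++O(\E(m))}V\int_{B(y,r)}|s|^2\,d\mu.
\]
\item We have $h^0(M)\le(m-g)^++O(\E(m))$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the coordinate of (H1), the function $\log|s|+C|z|^2$ is subharmonic. This proves (1).

For (2), use the frame \eqref{e:frame} and Lemma \ref{l:mean}. Here $T\ge(\eta/5)\log g$, and $2b-1=m/g-1+O(g^{-\eta})$ by \eqref{e:area}. Since $\psi_T$ is $1$-Lipschitz, \eqref{e:psi} and \eqref{e:area} give
\[
\frac V{4\pi}\,\psi_T(2b-1)\le(m-g)^++O\left(\frac{g^{1-\eta|m/g-1|/10}}{\log g}+g^{1-\eta}\right).
\]
The error term is $O(\E(m))$.

For (3), let $E$ be any finite-dimensional space of piecewise continuous $L^2$ sections of $M$, with orthonormal basis $(s_i)$. Then
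\begin{equation}\label{e:trace}
\dim E=\int_X\sum_i|s_i(y)|^2\,d\mu(y)=\int_X\sup_{s\in E,\ \|s\|=1}|s(y)|^2\,d\mu(y),
\end{equation}
where $\|\cdot\|$ is the $L^2$ norm. Take $E=H^0(X,M)$. Apply (2) on $X(R)$, and apply (1) on its complement, which has area $O(g^{1-\eta})$.
\end{proof}

Now fix a line bundle $L$ of degree $d$, with a uniform metric, such that
\begin{equation}\label{e:degree}
(1+\eta)g\le d\le Ag.
\end{equation}
Put $H=H^0(X,L)$ and $h=\dim H$. Since $d-g+1\le h\le d+1$, we have $h\asymp g$.

Fix also $x\in X(R)$, with a coordinate $z$ and a frame $\mathbf e$ as in \eqref{e:frame}. Define linear forms $\ell_j$ on $H$ by
\[
s=\Big(\sum_{j\ge0}\ell_j(s)z^j\Big)\mathbf e.
\]
The ball $B(x,R)$ is the disc $|z|<\varrho$, where $\varrho=\tanh(R/2)=1-O(g^{-\eta})$. On it, $g^{-C}\le|\mathbf e|\le1$. Lemma \ref{l:point}(1) and Cauchy's inequality give
\begin{equation}\label{e:cauchy}
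|\ell_j(s)|\le g^C\varrho^{-j}\|s\|.
\end{equation}

The next result is a stable form of Lemma \ref{l:point}(3) for the bundle $L(-nx)$.

\begin{proposition}\label{p:almost}
There is a constant $c_1>0$ such that the following holds with $\delta=\exp(-g^{1-c_1})$. Let $0\le n\le d$. Let $E\subset H$ be a subspace such that $|\ell_j(s)|\le\delta\|s\|$ for all $s\in E$ and all $j<n$. Then
\[
\dim E\le(d-n-g)^++O(\E(d-n)).
\]
\end{proposition}

\begin{proof}
The formula $|\cdot|_*=|\cdot|\,e^{nG(x,\cdot)}$ defines a uniform metric on $L(-nx)$. Let $\|\cdot\|_*$ be the corresponding $L^2$ norm. Let $\mathcal A$ be the annulus $r/2\le\dist(x,\cdot)\le2r$. By Lemma \ref{l:green}, we can choose $c_1\in(0,\eta]$ so that $G(x,\cdot)\le Cg^{-2c_1}$ on $\mathcal A$.

For $s\in E$, put
\[
s_-=\Big(\sum_{j<n}\ell_j(s)z^j\Big)\mathbf e\quad\text{on }B(x,R),\qquad
\tilde s=\begin{cases}s-s_-&\text{on }B(x,r),\\ s&\text{elsewhere.}\end{cases}
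\]
Then $\tilde s$ is a section of $L(-nx)$, holomorphic away from the boundary circle of $B(x,r)$. We have $|s_-|\le n\delta\|s\|$ pointwise, so $\|\tilde s\|\ge\|s\|/2$. In particular the linear map $s\mapsto\tilde s$ is injective. The lower bound for $G$ gives
\[
\|\tilde s\|_*\ge g^{-C}\|s\|.
\]
On $\mathcal A$, since $g$ is large, we therefore have
\begin{equation}\label{e:jump}
|s_-|_*\le n\exp(-g^{1-c_1}+Cg^{1-2c_1})\,\|s\|\le\|\tilde s\|_*.
\end{equation}

We claim that
\begin{equation}\label{e:sup}
|\tilde s(y)|_*\ll\|\tilde s\|_*\qquad\text{for all }y\in X.
\end{equation}
If $U_y$ misses the boundary circle, this is Lemma \ref{l:point}(1) applied to $\tilde s$. Otherwise $U_y\subset\mathcal A$. In that case apply the lemma to $s$, which is a holomorphic section of $L(-nx)$ on $U_y$, and use \eqref{e:jump} to replace $s$ by $\tilde s$ on both sides.

If $y\in X(R)$ and $\dist(x,y)>2r$, then $\tilde s$ is holomorphic on $B(y,r)$, and Lemma \ref{l:point}(2) applies with $m=d-n$. The other points $y$ form a set of area $O(g^{1-\eta}+e^{2r})=O(g^{1-\eta})$, on which we use \eqref{e:sup}. The proposition now follows from \eqref{e:trace} for the space $\{\tilde s:s\in E\}$.
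\end{proof}

We also need a weaker estimate that holds for every section.

\begin{lemma}\label{l:remez}
For every $s\in H$ with $\|s\|=1$ there is an index $j\le Cg$ such that $|\ell_j(s)|\ge e^{-Cg}$.
\end{lemma}

\begin{proof}
Comparing Laplacians, we find that $\log|s|=c_s-\sum_PG(P,\cdot)$ for some constant $c_s$, where $P$ runs over the $d$ zeros of $s$ with multiplicity. Lemma \ref{l:green} gives $\log|s|\le c_s+C\log g$. Since $\sup|s|\ge V^{-1/2}$, it follows that $c_s\ge-C\log g$.

By the last assertion of Lemma \ref{l:green}, the mean of $\log|s|$ over $|z|\le1/2$ is then at least $-C_1g$, for some constant $C_1$. Hence
\[
\sum_j|\ell_j(s)|\,2^{-j}\ge e^{-C_1g}.
\]
By \eqref{e:cauchy}, the terms with $j>C_2g$ contribute at most $\frac12e^{-C_1g}$ if $C_2$ is large enough. So $|\ell_j(s)|\ge\frac14e^{-C_1g}$ for some $j\le C_2g$.
\end{proof}

\subsection{A large minor}
Fix an orthonormal basis $s_1,\dots,s_h$ of $H$. Write $s_i=F_i\mathbf e$ near $x$, and let $D_S(x)$ be the minors of $F_1,\dots,F_h$ defined in Section \ref{s:local}. Their absolute values do not depend on the choice of orthonormal basis.

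\begin{theorem}\label{t:minor}
For every $x\in X(R)$ there is a set $S$ of $h$ non-negative integers such that
\[
w(S)\ll\frac{g^2}{\log^2g}\qquad\text{and}\qquad\log|D_S(x)|\ge-Cg^{2-c}.
\]
\end{theorem}

\begin{proof}
We choose the elements of $S$ in two rounds. Put $H_0=H$, and consider $n=0,\dots,d-1$ in turn. If the restriction of $\ell_n$ to $H_n$ has norm greater than $\delta$, select $n$ and put $H_{n+1}=H_n\cap\ker\ell_n$. Otherwise put $H_{n+1}=H_n$.

Each $\ell_j$ with $j<n$ has norm at most $\delta$ on $H_n$. Proposition \ref{p:almost} therefore gives
\[
\dim H_n\le(d-n-g)^++O(\E(d-n))\qquad(0\le n\le d).
\]
At most $\dim H_n$ of the selected indices are $\ge n$. By \eqref{e:sumE} and the inequality $h>d-g$, the sum of the selected indices is at most
\begin{equation}\label{e:indexsum}
\sum_{n=1}^d\big((d-n-g)^++O(\E(d-n))\big)\le\frac{h(h-1)}2+O\left(\frac{g^2}{\log^2g}\right).
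\end{equation}

The second round starts from $H_d$, which has dimension $k\ll\E(0)\le g^{1-c_0}$. As long as the current subspace is non-zero, Lemma \ref{l:remez} provides an index $j\le Cg$ such that $\ell_j$ has norm at least $e^{-Cg}$ on it. Select $j$, which cannot have been selected before, and intersect the subspace with $\ker\ell_j$. After $k$ steps we have selected $h$ indices in all. Let $S$ be the set of these indices. The second round adds $O(kg)=O(g^{2-c_0})$ to their sum, which proves the bound for $w(S)$.

The successive kernels form a complete flag in $H$. In an orthonormal basis adapted to this flag, the matrix of the selected linear forms is triangular. The absolute values of its diagonal entries are the norms tested above. Hence
\[
|D_S(x)|\ge\delta^he^{-Ckg}\ge\exp(-Cg^{2-c_1}-Cg^{2-c_0}).\qedhere
\]
\end{proof}

\section{Equidistribution of Weierstrass points}

\subsection{Setup and statement of the general result}
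Recall from \eqref{e:total} that $N_L$ is the total weight. Under \eqref{e:degree} we have $N_L\asymp g^3$.

\begin{theorem}\label{t:general}
Let $X$ be $(A,\eta)$-admissible, and let $L$ be a line bundle with $(1+\eta)g\le\deg L\le Ag$.
\begin{enumerate}
\item For every $P\in X$ we have $w_L(P)\ll_{A,\eta}g^2/\log^2g$.
\item For every $\phi\in C^2(X)$ we have
\[
\frac1{N_L}\sum_{P\in X}w_L(P)\phi(P)=\frac1V\int_X\phi\,d\mu+O_{A,\eta}\left(\frac{\|\phi\|_{C^2}}{\log g}\right).
\]
\end{enumerate}
\end{theorem}

Both parts are trivial for bounded $g$, so we keep the assumptions and notation of Section \ref{s:vanish}. The number of vanishing orders at $P$ that are at least $n$ is $h^0(L(-nP))$. Thus
\[
w_L(P)=\sum_{n=1}^dh^0(L(-nP))-\frac{h(h-1)}2,
\]
and part (1) follows from Lemma \ref{l:point}(3) and \eqref{e:indexsum}. It remains to prove part (2).

\subsection{Bounds for the Wronskian}
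For $1\le i\le h$, put $j_i=i(i-1)/2$. Let $\W_i$ be the Wronskian of $s_1,\dots,s_i$. It is a non-zero holomorphic section of $L^i\otimes\Omega^{j_i}$, given locally by $W_i(z)\,\mathbf e^i(dz)^{j_i}$, and it has $O(g^3)$ zeros.

Give $\Omega$ the metric induced by that of $X$, so that $\Delta\log|dz|=\kappa$. The Poincar\'e--Lelong formula reads
\begin{equation}\label{e:PL}
\Delta\log|\W_i|=2\pi\sum_P\delta_P-\frac{2\pi id}V+j_i\kappa,
\end{equation}
where $P$ runs over the zeros of $\W_i$ with multiplicity.

Put $u(y)=-\frac1{2\pi}\int_XG(y,\cdot)\,\kappa\,d\mu$. Then $\Delta u=\kappa+4\pi(g-1)/V$, and $u\ll\log g$ by Lemma \ref{l:green}. Comparing Laplacians, we obtain constants $C_i^*$, which may depend on all the data, such that
\begin{equation}\label{e:potential}
\log|\W_i|=C_i^*+j_iu-\sum_PG(P,\cdot)=C_i^*+O(g^2\log g)-\sum_PG(P,\cdot).
\end{equation}

For $x\in X(R)$, the quantities $\log|\W_h(x)|$ and $\log|D_{S_0}(x)|$ differ by a constant that depends only on $h$. Let $\Phi$ be the function on $X$ obtained by adding a constant to $\log|\W_h|$ so that
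\[
\Phi(x)=\log|D_{S_0}(x)|\qquad(x\in X(R)).
\]

\begin{proposition}\label{p:L1}
We have $\displaystyle\int_{X(R)}|\Phi|\,d\mu\ll\frac{g^3}{\log g}$.
\end{proposition}

\begin{proof}
Hadamard's inequality and \eqref{e:cauchy} give
\begin{equation}\label{e:upper}
\Phi(x)\le\sum_{j<h}(C\log g+Cjg^{-\eta})\ll g^{2-\eta}\qquad(x\in X(R)).
\end{equation}

For the lower bound, let $Z$ be the set of points within distance $2g^{-3}$ of a zero of one of $\W_1,\dots,\W_h$. There are $O(g^4)$ such zeros, so $\mu(Z)\ll g^{-2}$.

Let $x\in X(R)\setminus Z$. Every point of the disc $|z|\le g^{-3}/4$ about $x$ is at distance at least $g^{-3}$ from all these zeros. By \eqref{e:potential} and Lemma \ref{l:green}, the oscillation of $\log|\W_i|$ on this disc is $O(g^3\log g)$. The oscillation of $\log|\mathbf e^i(dz)^{j_i}|$ is $O(g^2)$. So the harmonic function $\log|W_i(z)|$ has oscillation $O(g^4)$. The gradient estimate for harmonic functions then gives $W_i'/W_i\ll g^7$ on the disc of half the radius.

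Proposition \ref{p:compare} therefore applies with $K=g^8$. Taking for $S$ the set provided by Theorem \ref{t:minor}, we get
\begin{equation}\label{e:lower}
\Phi(x)\ge\log|D_S(x)|-\log h!-Cw(S)\log g\ge-\frac{Cg^2}{\log g}
\qquad(x\in X(R)\setminus Z).
\end{equation}

It remains to treat $Z$. By \eqref{e:potential} we can write
\[
\Phi=C^*+O(g^2\log g)-\sum_Pw_L(P)G(P,\cdot)
\]
for a constant $C^*$. Evaluate this at one point where \eqref{e:lower} holds, and use the lower bound for $G$. This shows that $C^*\ge-Cg^2\log g$. By the last assertion of Lemma \ref{l:green},
\[
\int_Z(-\Phi)^+\,d\mu\ll\mu(Z)\,g^2\log g+g^3\mu(Z)^{1/2}\ll g^2.
\]
Together with \eqref{e:upper}, \eqref{e:lower} and $V\ll g$, this proves the proposition.
\end{proof}

\subsection{Proof of equidistribution}\label{s:proof}
We now prove part (2) of Theorem \ref{t:general}. Fix a smooth non-negative radial function $\vartheta$ on the hyperbolic plane, with integral $1$ and support in the ball of radius $1$. Put
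\[
\chi(y)=\int_{X(R+2)}\vartheta(\dist(x,y))\,d\mu(x).
\]
Then $\chi$ is smooth and supported in $X(R+1)$, with $0\le\chi\le1$ and $\|\chi\|_{C^2}\ll1$. Its integral is $\mu(X(R+2))$, so (H3) gives
\begin{equation}\label{e:chi}
\int_X(1-\chi)\,d\mu\ll g^{1-\eta}.
\end{equation}

Let $\nu=N_L^{-1}\sum_Pw_L(P)\delta_P$, which is a probability measure. Suppose that $\|\phi\|_{C^2}\le1$. We test \eqref{e:PL}, with $i=h$, against $\chi\phi$. Since $\kappa=-1$ on the support of $\chi$, we obtain
\[
N_L\int_X\chi\phi\,d\nu=\left(\frac{hd}V+\frac{h(h-1)}{4\pi}\right)\int_X\chi\phi\,d\mu
+\frac1{2\pi}\int_X\Phi\,\Delta(\chi\phi)\,d\mu.
\]
By \eqref{e:total} and \eqref{e:area}, the factor in parentheses is $(N_L/V)(1+O(g^{-\eta}))$. By Proposition \ref{p:L1}, the last integral is $O(N_L/\log g)$. Thus
\begin{equation}\label{e:cut}
\int_X\chi\phi\,d\nu=\frac1V\int_X\chi\phi\,d\mu+O\left(\frac1{\log g}\right).
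\end{equation}

Taking $\phi=1$ and using \eqref{e:chi}, we find that $\int_X(1-\chi)\,d\nu\ll1/\log g$. As $1-\chi\ge0$, we may now remove $\chi$ from both sides of \eqref{e:cut} at the cost of $O(1/\log g)$. This proves Theorem \ref{t:general}. \qed

\subsection{Admissibility of modular curves}
Let $\Gamma$ be a congruence subgroup of index $I$ containing $-1$. The constants in this subsection are absolute. Power-saving bounds of the following kind are known in much greater generality (compare \cite{Seven}); we include a short proof.

\begin{lemma}\label{l:fix}
Let $\gamma\in\SL_2(\Z)\setminus\{\pm1\}$ have entries at most $\Lambda$ in absolute value. Then $\gamma$ has $O(\Lambda^2I^{14/15})$ fixed points on $\Gamma\backslash\SL_2(\Z)$.
\end{lemma}

\begin{proof}
Let $\rho$ be an irreducible constituent of the permutation representation. Put $v=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, and let $q$ be the order of $\rho(v)$. The kernel of $\rho$ is a congruence subgroup containing $-1$, and all its cusps have width $q$. By Wohlfahrt's theorem \cite{Wohlfahrt} it contains $\Gamma(q)$.

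So $\rho$ is a tensor product of representations of the groups $\SL_2(\Z/p^a\Z)$ with $p^a\,\|\,q$. It follows that $\rho(v)$ has an eigenvalue $\zeta$ of order exactly $q$. Conjugation by diagonal matrices shows that $\zeta^{t^2}$ is also an eigenvalue, for each $t\in(\Z/q\Z)^\times$. Hence $\dim\rho\gg_\epsilon q^{1-\epsilon}$.

Write $\gamma=a+eY$, where $a$ and $e$ are integers with $1\le e\le2\Lambda$, and $Y$ is an integer matrix that is non-scalar modulo every prime. Put $q'=q/\gcd(q,e)$. An element of $\SL_2(\Z/q\Z)$ that commutes with $\gamma$ commutes with $Y$ modulo $q'$. It is therefore congruent to some $\alpha+\beta Y$ modulo $q'$, where
\[
f(\alpha,\beta):=\det(\alpha+\beta Y)\equiv1\pmod{q'}.
\]
Since $\alpha f_\alpha+\beta f_\beta=2f$, Hensel's lemma shows that this congruence has $O(p^k)$ solutions modulo each prime power $p^k$. The centralizer of $\gamma$ in $\SL_2(\Z/q\Z)$ thus has order $O_\epsilon(e^4q^{1+\epsilon})$. By orthogonality of characters, this order bounds $|\tr\rho(\gamma)|^2$. Consequently
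\[
|\tr\rho(\gamma)|\ll\Lambda^2q^{-1/3}\dim\rho.
\]

The multiplicity of $\rho$ is at most $\dim\rho$. So the constituents with $q\le Q$ have total dimension at most $\sum_{q\le Q}q^3\le Q^4$. The number of fixed points of $\gamma$ is therefore $O(Q^4+\Lambda^2Q^{-1/3}I)$. Take $Q=I^{1/5}$.
\end{proof}

We now put a smooth metric on $X_\Gamma$. At each cusp, scale the coordinate so that the cusp has width $1$. The regions of height greater than $2$ are then disjoint embedded punctured discs. The balls of radius $1/10$ about the elliptic points of $\Gamma\backslash\H$ are embedded cones, disjoint from each other and from these discs.

There are only three models for these regions: a cusp, and cones of orders $2$ and $3$. In a holomorphic coordinate on each model, the density of the hyperbolic metric tends to infinity at the centre. So we can fix on each model a smooth conformal metric that is everywhere at most the hyperbolic metric and agrees with it near the boundary. We use these metrics on the regions just described, and the hyperbolic metric on the rest of $X_\Gamma$.

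\begin{proposition}\label{p:modular}
Let $\eta=1/200$. There is an absolute constant $A$ such that $X_\Gamma$ is $(A,\eta)$-admissible whenever $g\ge2$. Moreover $I=12g+O(g^{1-\eta})$, and the modified regions have total hyperbolic area $O(g^{1-\eta})$.
\end{proposition}

\begin{proof}
There are finitely many subgroups of each index, so we may assume that $I$ is large.

Hyperbolic elements of $\Gamma$ have trace at least $3$ in absolute value. So a point that is moved a very short distance by an element of $\Gamma\setminus\{\pm1\}$ lies deep inside one of the modified regions. As the metrics on these regions come from three fixed models, (H1) holds.

The Dirichlet integral is conformally invariant, and our area measure is at most the hyperbolic one. Selberg's bound $\lambda_1\ge3/16$ for congruence subgroups \cite{Selberg} thus gives
\[
\inf_a\int|f-a|^2\,d\mu\le\inf_a\int_{\Gamma\backslash\H}|f-a|^2\,\frac{dx\,dy}{y^2}\le\frac{16}3\int|\nabla f|^2\,d\mu
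\]
for smooth $f$ on $X_\Gamma$. This proves (H2).

For (H3), put $\tau=\eta\log I$. Call a point of $\Gamma\backslash\H$ \emph{good} if the ball of radius $\tau+2$ about one of its lifts is disjoint from its translates by $\Gamma\setminus\{\pm1\}$. The ball of radius $\tau$ about a good point misses the modified regions, because every point of those regions is moved a distance less than $1$ by some element of $\Gamma\setminus\{\pm1\}$. So good points lie in $X_\Gamma(\tau)$.

The points lying above $\{z\in\F:\operatorname{Im}z>I^\eta\}$ have hyperbolic area $I^{1-\eta}$. Suppose that $z\in\F$ has $\operatorname{Im}z\le I^\eta$, and that $\gamma_0z$ is not good, where $\gamma_0\in\SL_2(\Z)$. Then the coset $\Gamma\gamma_0$ is fixed by some $\gamma\ne\pm1$ with $\dist(z,\gamma z)\le2\tau+4$. Hence $\dist(i,\gamma i)\le4\eta\log I+O(1)$, and the entries of $\gamma$ are at most $\Lambda=CI^{2\eta}$. There are $O(\Lambda^4)$ such matrices. By Lemma \ref{l:fix}, the number of cosets fixed by at least one of them is
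\[
O(\Lambda^6I^{14/15})=O(I^{3/50+14/15})=O(I^{1-\eta}).
\]
So the points that are not good have hyperbolic area $O(I^{1-\eta})$. The same bound holds for their area in the new metric.

The total hyperbolic area is $\pi I/3$. The Gauss--Bonnet theorem for the new metric now gives $4\pi(g-1)=\pi I/3+O(I^{1-\eta})$. The formula for $I$ follows. So does (H3), since $\eta\log g\le\tau$.
\end{proof}

\subsection{The proofs of Theorems \ref{t:equi}, \ref{t:weight} and \ref{t:other}}
We may assume that $g$ is large, so that $L=\Omega$ satisfies \eqref{e:degree}.

\begin{proof}[Proof of Theorem \ref{t:equi}]
We may take $\phi$ real. For any choice of signs $\epsilon_\gamma$, indexed by $\Gamma\backslash\SL_2(\Z)$, define a function on $X_\Gamma$ by $\gamma z\mapsto\epsilon_\gamma\phi(z)$ for $z\in\F$, and by zero elsewhere. Its support meets each modified region in a compact part of the punctured model that depends only on $\phi$. Its $C^2$ norm is therefore $O_\phi(1)$. Theorem \ref{t:general}, Proposition \ref{p:modular} and \eqref{e:area} give
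\[
\sum_\gamma\epsilon_\gamma\left(\sum_{z\in\F}w(\gamma z)\phi(z)-\frac{g^2}{4\pi}\int_\F\phi\,\frac{dx\,dy}{y^2}\right)\ll_\phi\frac{g^3}{\log g}.
\]
Choose the signs so that every term is non-negative, and divide by $Ig^2/12$. This gives the stated estimate.

Given $\epsilon>0$, choose $\phi$ with $0\le\phi\le1$ and $\frac3\pi\int\phi\,y^{-2}\,dx\,dy\ge1-\epsilon$. The total weight $g^3-g$ is $(1+o(1))Ig^2/12$. So the estimate shows that the part of the total weight not counted by $\phi$ has proportion at most $\epsilon+o(1)$. Letting $\epsilon\to0$ gives the two remaining assertions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:weight}]
By Proposition \ref{p:modular}, the upper bound for $h^0(M)$ is Lemma \ref{l:point}(3). The lower bound is the Riemann--Roch inequality. The bound for $w(P)$ is Theorem \ref{t:general}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:other}]
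By Theorem \ref{t:general}, it suffices to check Definition \ref{d:adm} for the hyperbolic metric. Condition (H1) follows from a lower bound for the systole.

In case (1), the systole is at least the least translation length of a hyperbolic element of $\Gamma_*$. We have $\lambda_1\ge3/16$, by the Jacquet--Langlands correspondence \cite{JL} and the bound of Gelbart and Jacquet \cite{GJ}. It is proved in \cite{Seven} that there are $a,a'>0$, depending only on $\Gamma_*$, such that the points of $\Gamma\backslash\H$ with injectivity radius less than $a\log V$ have area at most $V^{1-a'}$. This gives (H3).

In case (2), Mirzakhani \cite{Mirzakhani} proved that the systole is less than a small number $t$ with probability $O(t^2)$. She also proved that $\lambda_1$ exceeds an absolute positive constant with probability tending to $1$. Monk \cite{Monk} proved that, with probability tending to $1$, the points with injectivity radius less than $\frac16\log g$ have area $O(g^{2/3})$. So for large $g$ the surface is $(A_\epsilon,1/6)$-admissible with probability at least $1-\epsilon$.
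\end{proof}

\begin{thebibliography}{99}

\bibitem{Seven}
M.~Abert, N.~Bergeron, I.~Biringer, T.~Gelander, N.~Nikolov, J.~Raimbault, and I.~Samet.
On the growth of $L^2$-invariants for sequences of lattices in Lie groups.
\emph{Ann. of Math. (2)}, 185:711--790, 2017.

\bibitem{AO}
S.~Ahlgren and K.~Ono.
Weierstrass points on $X_0(p)$ and supersingular $j$-invariants.
\emph{Math. Ann.}, 325:355--368, 2003.

\bibitem{Amini}
O.~Amini.
Equidistribution of Weierstrass points on curves over non-Archimedean fields.
Preprint, 2014.

\bibitem{Atkin}
A.~O.~L. Atkin.
Weierstrass points at cusps of $\Gamma_0(n)$.
\emph{Ann. of Math. (2)}, 85:42--45, 1967.

\bibitem{Brooks}
R.~Brooks.
Platonic surfaces.
\emph{Comment. Math. Helv.}, 74:156--170, 1999.

\bibitem{Burnol}
J.-F. Burnol.
Weierstrass points on arithmetic surfaces.
\emph{Invent. Math.}, 107:421--432, 1992.

\bibitem{DW}
D.~L. DeGeorge and N.~R. Wallach.
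Limit formulas for multiplicities in $L^2(\Gamma\backslash G)$.
\emph{Ann. of Math. (2)}, 107:133--150, 1978.

\bibitem{GJ}
S.~Gelbart and H.~Jacquet.
A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$.
\emph{Ann. Sci. \'Ecole Norm. Sup. (4)}, 11:471--542, 1978.

\bibitem{Grigoryan}
A.~Grigor'yan.
Gaussian upper bounds for the heat kernel on arbitrary manifolds.
\emph{J. Differential Geom.}, 45:33--52, 1997.

\bibitem{JL}
H.~Jacquet and R.~P. Langlands.
\emph{Automorphic forms on $\mathrm{GL}(2)$}.
Lecture Notes in Mathematics 114. Springer, 1970.

\bibitem{LN}
J.~Lehner and M.~Newman.
Weierstrass points of $\Gamma_0(n)$.
\emph{Ann. of Math. (2)}, 79:360--368, 1964.

\bibitem{LY}
P.~Li and S.-T. Yau.
On the parabolic kernel of the Schr\"odinger operator.
\emph{Acta Math.}, 156:153--201, 1986.

\bibitem{Mirzakhani}
M.~Mirzakhani.
Growth of Weil--Petersson volumes and random hyperbolic surfaces of large genus.
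\emph{J. Differential Geom.}, 94:267--300, 2013.

\bibitem{Monk}
L.~Monk.
Benjamini--Schramm convergence and spectra of random hyperbolic surfaces of high genus.
\emph{Anal. PDE}, 15:727--752, 2022.

\bibitem{Neeman}
A.~Neeman.
The distribution of Weierstrass points on a compact Riemann surface.
\emph{Ann. of Math. (2)}, 120:317--328, 1984.

\bibitem{Ogg}
A.~P. Ogg.
On the Weierstrass points of $X_0(N)$.
\emph{Illinois J. Math.}, 22:31--35, 1978.

\bibitem{Olsen}
B.~A. Olsen.
On higher order Weierstrass points.
\emph{Ann. of Math. (2)}, 95:357--364, 1972.

\bibitem{Petersson}
H.~Petersson.
Zwei Bemerkungen \"uber die Weierstrasspunkte der Kongruenzgruppen.
\emph{Arch. Math.}, 2:246--250, 1950.

\bibitem{Polya}
G.~P\'olya.
On the mean-value theorem corresponding to a given linear homogeneous differential equation.
\emph{Trans. Amer. Math. Soc.}, 24:312--324, 1922.

\bibitem{Rohrlich}
D.~E. Rohrlich.
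Weierstrass points and modular forms.
\emph{Illinois J. Math.}, 29:134--141, 1985.

\bibitem{Rudnick}
Z.~Rudnick.
On the asymptotic distribution of zeros of modular forms.
\emph{Int. Math. Res. Not.}, (34):2059--2074, 2005.

\bibitem{SX}
P.~Sarnak and X.~Xue.
Bounds for multiplicities of automorphic representations.
\emph{Duke Math. J.}, 64:207--227, 1991.

\bibitem{Schoeneberg}
B.~Schoeneberg.
\"Uber die Weierstrass-Punkte in den K\"orpern der elliptischen Modulfunktionen.
\emph{Abh. Math. Sem. Univ. Hamburg}, 17:104--111, 1951.

\bibitem{Selberg}
A.~Selberg.
On the estimation of Fourier coefficients of modular forms.
In \emph{Proc. Sympos. Pure Math.}, volume VIII, pages 1--15. Amer. Math. Soc., 1965.

\bibitem{SZ}
B.~Shiffman and S.~Zelditch.
Distribution of zeros of random and quantum chaotic sections of positive line bundles.
\emph{Comm. Math. Phys.}, 200:661--683, 1999.

\bibitem{Wohlfahrt}
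K.~Wohlfahrt.
An extension of F.~Klein's level concept.
\emph{Illinois J. Math.}, 8:529--535, 1964.

\end{thebibliography}

\end{document}
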